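# Soundproof models of a stratified atmosphere: uniform existence and the sharp range of validity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the non-isentropic compressible Euler equations with gravity between two rigid isentropic walls. The Mach number is $\varepsilon$, and the background potential temperature varies by $\varepsilon^\mu$, with an arbitrary smooth stable profile. For $0\le\mu<2$ we prove existence on a time interval independent of $\varepsilon$, for Sobolev data containing sound, internal waves and vortical motion of order one. We then prove that the pseudo-incompressible and anelastic models approximate these solutions on the advective time scale if $\mu>2/3$, and that both fail if $0<\mu\le2/3$. This establishes the threshold predicted by Klein, Achatz, Bresch, Knio and Smolarkiewicz.

## 1. Introduction

### 1.1. The equations

Let $\mathcal D=\mathbb T^2\times(0,1)$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with coordinates $(x,z)$. The velocity is $u=(v,w)$, with $w=0$ on the walls $z=0,1$. Write $D_t=\partial_t+u\cdot\nabla$. In terms of the potential temperature $\theta$ and the Exner pressure $\varpi$, an ideal gas with exponent $\gamma>1$ obeys
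$$D_t\theta=0,\qquad D_tu+\varepsilon^{-2}(\theta\nabla\varpi+e_z)=0,\qquad D_t\varpi+(\gamma-1)\varpi\operatorname{div}u=0 .$$

Fix $\Theta\in C^\infty([0,1])$ with $\Theta\ge0$ and $\Theta'>0$. For $0\le\mu<2$ set
$$\kappa=\varepsilon^\mu,\qquad \delta=\varepsilon^{1-\mu/2},\qquad \eta=\varepsilon/\delta=\sqrt\kappa .$$
The hydrostatic background is $\bar\theta=1+\kappa\Theta$, $\bar\varpi'=-1/\bar\theta$, with $\bar\varpi(1)>0$ fixed. Put $P=\bar\varpi^{1/(\gamma-1)}$ and $\bar a=1/((\gamma-1)\bar\varpi)$. Substituting $\varpi=\bar\varpi+\varepsilon q$ and $\theta=\bar\theta+\kappa\delta b$ gives, with no approximation,
$$\begin{gathered}
D_tq+(\gamma-1)q\operatorname{div}u+\frac{\operatorname{div}(Pu)}{\varepsilon\bar aP}=0,\\
D_tu+\frac\theta\varepsilon\nabla q=\frac{b}{\delta\bar\theta}e_z,\qquad D_tb+\frac{\Theta'}\delta w=0 .
\end{gathered}\tag{E}$$
Sound, internal waves and advection have time scales $\varepsilon$, $\delta$ and $1$.

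The pseudo-incompressible model [7] and the anelastic model [13] keep the equation for $b$ and replace the other two by
$$\operatorname{div}(Pu)=0,\qquad D_tu+\theta\nabla p=\frac{b}{\delta\bar\theta}e_z,\tag{PI}$$
$$\operatorname{div}(Pu/\bar\theta)=0,\qquad D_tu+\nabla p=\frac{b}{\delta\bar\theta}e_z.\tag{AN}$$
Both models are still singular as $\varepsilon\to0$.

### 1.2. Previous results

Klein, Achatz, Bresch, Knio and Smolarkiewicz [11] compared the linear internal waves of these systems. They concluded formally that the soundproof models are valid on the advective time scale when $\mu>2/3$.

Bresch, Klein and Liu [2] identified three obstacles to a proof: the three time scales, the variable coefficients of the fast operator, and the bottom boundary. They overcame the first for a modified system. In that system the layer is shallow, the buoyancy frequency is constant, and gravity vanishes at the walls, so that the problem becomes vertically periodic. The general three-scale theory [5, 20] also concerns fast operators with constant coefficients.

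Rigorous anelastic limits are known when there are no fast internal waves. See [14, 16] for isentropic viscous flow, [8] for temperature variations of order $\varepsilon^2$, and [3] for well-prepared inviscid flow. Without gravity, uniform existence for general data is due to Métivier and Schochet [15], and to Alazard [1] in domains with walls.

Uniform existence has been an obstacle even for incompressible stratified fluids. Desjardins, Lannes and Saut [6] proved it under the Boussinesq approximation, for constant buoyancy frequency, and for data with many normal derivatives vanishing at the walls. Without these assumptions, the existence times in [6] and in Fradin [9] are $O(\delta)$ in our units. Klein and Liu [12] studied the boundary layer that forms when the wall conditions are dropped.

### 1.3. Results

Fix an integer $m\ge10$. Call a datum *admissible* if $b_0=w_0=0$ on the walls and:

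- for (E), it lies in $H^{m+1}$ and satisfies the compatibility conditions $\partial_t^jw|_{t=0}=0$ on the walls for $j\le m$, which are necessary for an $H^{m+1}$ solution;
- for (PI) or (AN), it is smooth and satisfies the divergence constraint.

No smallness of any wave component is assumed. Define
$$\mathcal N_T(V)=\sup_{t\le T}\sum_{|\alpha|\le m-1}\|(\partial_1,\partial_2,\delta\partial_z)^\alpha V\|_{H^1}+\|\nabla V\|_{L^4(0,T;L^\infty)} .$$

**Theorem 1 (uniform existence).** *Let $0\le\mu<2$ and $M_0>0$. There are $T,C,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, every admissible datum of $H^{m+1}$ norm at most $M_0$ for (E), (PI) or (AN) has a unique $H^{m+1}$ solution on $[0,T]$. It satisfies $\mathcal N_T(q,u,b)\le C$, with $q$ omitted for the soundproof models.*

Let $P_\circ,a_\circ$ be the values of $P,\bar a$ at $\kappa=0$. Let $\mathbb P$ be the orthogonal projection in $L^2(P_\circ\,dx\,dz)$ whose kernel consists of the gradients. It removes the acoustic part of the velocity. For a solution $(q,u,b)$ of (E) and a soundproof solution $(u^*,b^*)$, set
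$$d(t)=\|(\mathbb Pu-u^*,\,b-b^*)(t)\|_{L^2},\qquad E_{\rm ac}(t)=\frac12\int P_\circ\big(|u-\mathbb Pu|^2+a_\circ q^2\big).$$

**Theorem 2 (validity).** *Let $2/3<\mu<2$ and $\varrho=\varepsilon^{\mu/2}+\varepsilon^{3\mu/2-1}$. For the solutions of Theorem 1 and either soundproof model,*
$$\sup_{t\le T}\big(d(t)+|E_{\rm ac}(t)-E_{\rm ac}(0)|\big)\le C\big(d(0)+\varrho\big).$$

Thus both models follow the mean flow and the internal waves, including their phases, even in the presence of sound of order one. If $d(0)$ and $E_{\rm ac}(0)$ tend to zero, then $(q,u-u^*,b-b^*)\to0$ in $L^\infty(0,T;L^2)$.

**Theorem 3 (sharpness).** *Let $0<\mu\le2/3$. For every $\Theta$ and either model, there is $b_0\in C_c^\infty(\mathcal D)$, independent of $\varepsilon$, such that the solutions with data $q_0=0$, $u_0=u_0^*=0$, $b_0^*=b_0$ satisfy*
$$\liminf_{\varepsilon\to0}\ \sup_{t\le T}d(t)>0 .$$

The proof of Theorem 1 has two further consequences. The first removes, in the horizontally periodic setting, the restrictions of [6] listed above, apart from constant density on the walls.

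**Corollary 4.** *Let $\bar\rho>0$ be smooth on $[0,1]$ with $\bar\rho'<0$. Consider*
$$\rho D_tu+\nabla p+\rho e_z=0,\qquad D_t\rho=0,\qquad \operatorname{div}u=0 .$$
*There are $T,\delta_0>0$ such that smooth divergence-free data with $w_0=\rho_0-\bar\rho=0$ on the walls and $\|(u_0,\rho_0-\bar\rho)\|_{H^{11}}\le\delta\le\delta_0$ have lifespan at least $T/\delta$.*

The second identifies the mean flow, also for stratification of order one. Let $\mathbb P_h$ be the Leray projection on $\mathbb T^2$.

**Corollary 5.** *Let $0\le\mu<2$, and consider solutions of (E) as in Theorem 1 with $v(0)\to v_0$ in $L^2$. Then $\mathbb P_hv\to\bar v$ in $C([0,T];L^2)$ and $u\rightharpoonup(\bar v,0)$. For each $z$, $\bar v$ solves the two-dimensional incompressible Euler equations with datum $\mathbb P_hv_0(\cdot,z)$.*

The condition $b_0=0$ on the walls says that they are isentropic. Section 5.4 shows that the bound in Theorem 1 is false if $b_0$ varies along a wall.

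### 1.4. Method

We use isentropic coordinates, as in [9], and control sound by time derivatives, as in [1, 18]. Two further ingredients are needed.

First, the inverse of the fast linear operator is, at each nonzero horizontal frequency and on the wave components, a first-order differential operator in the vertical variable. It commutes with the fast flow. This gives an energy for one vertical derivative in which all singular terms cancel.

Second, we need a Lipschitz bound. The odd extension of the vertical shear jumps at the walls, so it lies only in $B^{1/2}_{2,\infty}$, which just fails to embed in $L^\infty$. We propagate this endpoint regularity and recover the missing logarithm from the vertical dispersion of internal waves. This uses Strichartz estimates on frequency-dependent time intervals, an idea taken from [4].

## 2. A general system in isentropic coordinates

### 2.1. The system

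In Sections 2–5, the parameters $0<\varepsilon\le\delta$ are independent and $\eta=\varepsilon/\delta$. For $U=(q,u,\zeta)$ and $r=z-\delta\zeta$, consider
$$\begin{aligned}
&a(z,\varepsilon q)D_tq+\varepsilon^{-1}\big(\operatorname{div}u+\ell(z)w\big)=c(z,\varepsilon q)\,qw,\\
&\sigma(r)D_tu+\varepsilon^{-1}\nabla q+\delta^{-1}n(r,z)\zeta e_z=0,\\
&D_t\zeta=\delta^{-1}w,
\end{aligned}\tag{S}$$
with $\ell=P'/P$ and $w=\zeta=0$ on the walls. The profiles $P,\sigma,n,a,c$ range over a set bounded in $C^\infty$, and the first four have a common positive lower bound. The second argument of $a,c$ lies in a fixed interval $[-q_*,q_*]$.

Let (S$_0$) be the system obtained by replacing the first equation by $\operatorname{div}(Pu)=0$, and $q/\varepsilon$ by $p$. Admissibility is defined as before, with $\zeta$ in place of $b$.

**Theorem 6.** *Given $M_0$, there are $T,C,\delta_0>0$ such that the conclusion of Theorem 1 holds for (S) and (S$_0$), with $\zeta$ in place of $b$, whenever $0<\varepsilon\le\delta\le\delta_0$.*

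To recover our three systems, define $r$ by $\theta=\bar\theta(r)$. Then
$$b=\delta^{-1}\big(\Theta(z-\delta\zeta)-\Theta(z)\big).$$
For small $\delta$ this is a uniformly smooth, invertible change of unknown, and $b=0$ exactly when $\zeta=0$. Systems (E) and (PI) become (S) and (S$_0$) with
$$a=\frac1{(\gamma-1)(\bar\varpi+\varepsilon q)},\quad c=\frac{a\bar\varpi'}{\bar\varpi},\quad\sigma=\frac1{\bar\theta},\quad n=\frac{\Theta(z)-\Theta(r)}{(z-r)\bar\theta(r)\bar\theta(z)} .$$
System (AN) is (S$_0$) with $(P,\sigma,n)$ replaced by $(P/\bar\theta,\,1,\,\bar\theta(r)n)$.

For fixed parameters, (S) is the symmetric non-isentropic Euler system with entropy variable $r$, smooth coefficients and undifferentiated source terms. We use its standard local theory [18]. Compatible $H^{m+1}$ data have a unique solution in $\bigcap_{j\le m+1}C^j_tH^{m+1-j}$. This solution continues as long as its $H^{m+1}$ norm is bounded and $|\varepsilon q|\le q_*/2$. Energy identities at top order are justified by the equality of weak and strong solutions for such boundary problems [17].

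### 2.2. Coordinates and norms

The function $r$ is transported and equals $z$ on the walls. From here to the end of Section 4 we use $(t,x,r)$ as independent variables. Then $z=r+\delta\zeta$, the Jacobian is $J=1+\delta\zeta_r$, and $D_t$ becomes
$$D=\partial_t+v\cdot\nabla_h,\qquad\nabla_h=(\partial_1,\partial_2).$$
The symbols $\nabla,\operatorname{div},\operatorname{curl}$ now denote the flat operators in $(x,r)$. Introduce
$$Z=(Z_0,Z_1,Z_2,Z_3)=(\varepsilon\partial_t,\partial_1,\partial_2,\delta\partial_r).$$
The physical gradient $\nabla^z$ has components
$$\nabla_h^z=\nabla_h-J^{-1}\nabla_h\zeta\,Z_3,\qquad\partial_z=J^{-1}\partial_r .\tag{2.1}$$

With $\|\cdot\|$ the $L^2$ norm, put
$$M(t)=\sum_{|\alpha|\le m+1}\|Z^\alpha U\|+\sum_{|\alpha|\le m}\|Z^\alpha\partial_rU\|,\qquad A(t)=\|\partial_rU\|_{L^\infty}.$$
We assume on $[0,T]$, with $T\le1$, that
$$M\le M_1,\qquad \tfrac12\le J\le2,\qquad|\varepsilon q|\le q_*/2 .\tag{2.2}$$
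Constants $C_0$ depend only on $m$, $M_0$ and the bounds on the profiles. Constants $C_1$ may also depend on $M_1$.

For small $\delta$, the initial change of coordinates and its inverse are bounded in $H^{m+1}$. By (S), $Z_0U$ is a uniformly smooth function of $(r,U,\nabla U)$. Hence
$$\|Z_0^jU(0)\|_{H^{m+1-j}}\le C_0\qquad(0\le j\le m+1).\tag{2.3}$$
The one-dimensional Gagliardo–Nirenberg inequality in $r$, with values in $H^2_x$, gives
$$A\le C_0\,\delta^{-1/2}M.\tag{2.4}$$

Let $\mathbf g=(U,ZU)$. The letter $G$ denotes any smooth function of $(r,\mathbf g)$ whose derivatives are bounded, uniformly in the parameters, on the range allowed by (2.2). It may be vector or matrix valued. For example, $J^{-1}$ is a $G$.

Let $\mathcal R_k$ be the class of finite sums of products
$$G\;(Z^{\beta_1}\mathbf g)\cdots(Z^{\beta_l}\mathbf g)\;Z^{\beta_0}\partial_rU,\qquad\sum_i|\beta_i|\le k,$$
where the last factor may be absent. If it is always absent, we call the sum *regular*. Each product contains at most one factor with an unweighted derivative $\partial_r$. The chain and Leibniz rules give
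$$Z\mathcal R_k\subset\mathcal R_{k+1},\qquad\partial_rG\in\mathcal R_1,\qquad[Z^\alpha,D]\mathcal R_0\subset\mathcal R_{|\alpha|}.\tag{2.5}$$

**Lemma 7.** *If $R\in\mathcal R_{m-1}$, then $\|R\|\le C_1$. If $R\in\mathcal R_m$, then $\|R\|\le C_1(1+A)$ and $\|\delta R\|\le C_1\delta^{1/2}$. In particular $\|G\|_{H^1_rH^{m-2}_x}\le C_1$.*

*Proof.* By the Sobolev inequalities in $r$ and in $x$, the following are bounded by $C_0M$:

- $Z^\beta\mathbf g$ in $L^2$, $L^\infty_rL^2_x$ and $L^\infty$, for $|\beta|\le m$, $m-1$ and $m-3$ respectively;
- $Z^\beta\partial_rU$ in $L^2$ and $L^2_rL^\infty_x$, for $|\beta|\le m$ and $m-2$ respectively.

If $|\beta_i|\le m-3$ for all $i\ge1$, put the last factor in $L^2$. Otherwise we may suppose $|\beta_1|\ge m-2$, and all other indices have length at most $2$. If $|\beta_1|\le m-1$, use $L^\infty_rL^2_x\cdot L^2_rL^\infty_x\subset L^2$. If $|\beta_1|=m$, then $\beta_0=0$ and the last factor is bounded by $A$. The remaining claims follow from (2.4) and (2.5). ∎

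### 2.3. Vorticity and thickness

Write $a_0(r)=a(r,0)$ and $n_0(r)=n(r,r)$. Unless another argument is shown, $P,\ell,\sigma$ are evaluated at $r$. Define the thickness variable
$$h=P^{-1}(P\zeta)_r+\eta a_0q.\tag{2.6}$$
Define $\Omega=(\Omega_1,\Omega_2)$ and $\Gamma$ through the one-form $\mathsf p=\sigma(v\cdot dx+w\,dz)$ by
$$d\mathsf p=\sum_j\Omega_j\,dr\wedge dx_j+\Gamma\,dx_1\wedge dx_2 .$$

**Lemma 8.** *With $R$ denoting elements of $\mathcal R_0$, we have*
$$\partial_r(q,v,w,\zeta)=(0,\Omega/\sigma,0,h)+G,\tag{2.7}$$
$$\begin{gathered}
\nabla q=-\sigma Z_0u-\eta n_0\zeta e_z+\delta R,\qquad\operatorname{div}u=-a_0Z_0q-\ell w+\delta R,\\
\operatorname{curl}(\sigma u)=(-\Omega_2,\Omega_1,\Gamma)+\delta R .
\end{gathered}\tag{2.8}$$
*Moreover $D\Gamma=G$, and*
$$\begin{aligned}
Dh&=-\delta^{-1}\operatorname{div}_hv+Gh+G,\\
D\Omega&=\delta^{-1}n_0\nabla_h\zeta+G\Omega+G,\\
D\nabla_h\zeta&=\delta^{-1}\sigma^{-1}\big((\sigma v)_r-\Omega\big)+R,\\
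D(\eta\sigma v)&=-\delta^{-1}\nabla_hq+G .
\end{aligned}\tag{2.9}$$
*Each singular term in (2.9) has the form $\delta^{-1}G$.*

*Proof.* Since $\varepsilon DU=G$, system (S) gives $\nabla^zq=G$ and $\operatorname{div}^zu=G$. Also
$$\operatorname{div}^zu=\operatorname{div}_hv+J^{-1}(w_r-\nabla_h\zeta\cdot Z_3v).$$
Hence $q_r=G$ and $w_r=G$. Now $\nabla^z=\nabla-\delta J^{-1}\nabla\zeta\,\partial_r$, so the first two identities in (2.8) follow from (S).

Next, $\mathsf p=\sigma(v\cdot dx+w\,dr)+\delta\sigma w\,d\zeta$. The components of $\delta\,d(\sigma w)\wedge d\zeta$ are both of the form $\delta R$ and of the form $G$. This proves the curl identity, and shows that $\Gamma$ and $(\sigma v)_r-\Omega$ are of the form $G$. Together with (2.6), it proves (2.7).

We have $DJ=J(\operatorname{div}^zu-\operatorname{div}_hv)$. Therefore
$$Dh=-\delta^{-1}\operatorname{div}_hv+\zeta_r(\operatorname{div}^zu-\operatorname{div}_hv)+\delta^{-1}\big(\operatorname{div}^zu+\ell w+a_0\varepsilon Dq\big).$$
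The last bracket equals
$$(\ell(r)-\ell(z))w+(a_0-a)\varepsilon Dq+\varepsilon cqw=\delta G .$$
This gives the equation for $h$.

The operator $\partial_t+\operatorname{Lie}_v$ commutes with $d$ and acts as $D$ on functions. Since $Dx=v$, $Dz=w$ and $Dr=0$, we obtain, with $B(r,z)=(z-r)n(r,z)$,
$$(\partial_t+\operatorname{Lie}_v)\mathsf p=\tfrac12\sigma\,d|u|^2-\varepsilon^{-1}dq-\delta^{-2}B\,dz .\tag{2.10}$$
Apply $d$. This gives $D\Gamma=-\Gamma\operatorname{div}_hv$ and, with $v^\perp=(-v_2,v_1)$,
$$D\Omega_j+\partial_jv\cdot\Omega+\Gamma\,\partial_rv^\perp_j=\tfrac12\sigma'\partial_j|u|^2-\delta^{-1}B_r(r,z)\,\partial_j\zeta .$$
Here $B_r$ is the derivative in the first argument, so $B_r=-n_0+\delta G$. By (2.7), this is the equation for $\Omega$.

The third equation follows from $D\nabla_h\zeta=\delta^{-1}\nabla_hw+G$ and the curl identity. The fourth is $\eta$ times the horizontal momentum equation, whose remainder is $J^{-1}q_r\nabla_h\zeta=G$. ∎

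## 3. The energy estimate

**Proposition 9.** *Under (2.2),*
$$M(t)\le C_0e^{C_1t}\Big(1+C_1\int_0^t(1+A)\Big)+C_1\delta^{1/2}.$$

*Proof.* **Step 1: vorticity and thickness.** Set
$$\mathcal E_1=\sum_{|\alpha|\le m}\int P\Big(\sigma|Z^\alpha h|^2+\frac{|Z^\alpha\Omega|^2}{n_0}+\sigma|Z^\alpha\nabla_h\zeta|^2+a_0|Z^\alpha(\eta\sigma v)|^2+|Z^\alpha\Gamma|^2\Big).$$
Apply $Z^\alpha$ to (2.9) and to the equation for $\Gamma$. By (2.5), the commutators with $D$ and the differentiated remainders lie in $\mathcal R_m$. Since $D$ is horizontal, transport produces no boundary terms.

If $Z^\alpha=Z_3Z^{\alpha'}$, the singular terms also lie in $\mathcal R_m$, because $\delta^{-1}Z^\alpha G=Z^{\alpha'}\partial_rG$.

If $\alpha_3=0$, then $Z^\alpha$ commutes with functions of $r$. Denote its action by a dot. The singular terms contribute $2/\delta$ times
$$\int P\Big(-\sigma\dot h\operatorname{div}_h\dot v+\nabla_h\dot\zeta\cdot(\sigma\dot v)_r-\eta a_0\sigma\dot v\cdot\nabla_h\dot q\Big),$$
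the two terms containing $\dot\Omega$ having cancelled. Integrate by parts, using $\dot\zeta=0$ on the walls. By (2.6), the result is
$$\int\sigma\operatorname{div}_h\dot v\,\big(-P\dot h+(P\dot\zeta)_r+P\eta a_0\dot q\big)=0 .$$

**Step 2: sound.** Write (S) as $DU+\mathcal LU=F_0$, where $F_0=(cqw/a,0,0)$ and
$$\varepsilon\mathcal LV=\Big(a^{-1}\big(\operatorname{div}^zV_u+\ell(z)V_w\big),\ \sigma^{-1}\big(\nabla^zV_q+\eta nV_\zeta e_z\big),\ -\eta V_w\Big).$$
On fields with $V_w=0$ on the walls, $\mathcal L$ is skew-symmetric for the norm
$$|V|_*^2=\int P(z)J\,\big(a|V_q|^2+\sigma|V_u|^2+n|V_\zeta|^2\big).$$
The weights lie between $1/C_0$ and $C_0$. Their $D$-derivatives have the form $G$.

Let $\mathcal T=\varepsilon D$. It commutes with $D$ and is tangent to the walls. The $D$-derivatives of the coefficients of $\varepsilon\mathcal L$ have the form $G$, and
$$[D,\partial_i^z]=-\partial_i^zv\cdot\nabla_h^z-\partial_i^zw\,\partial_z .$$
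Since $\nabla^zw=G$ and $\nabla^zv\in\mathcal R_0$, formula (2.1) gives
$$[\mathcal T,\mathcal L]V=[D,\varepsilon\mathcal L]V=R\,ZV+G\,\partial_rV+GV,\qquad R\in\mathcal R_0 .$$
Now $Z\mathcal T^iU$ is a regular element of $\mathcal R_i$, and $\partial_r\mathcal T^iU\in\mathcal R_i$. Hence, for $j\le m+1$,
$$(D+\mathcal L)\mathcal T^jU=\mathcal T^jF_0-\sum_{i<j}\mathcal T^{j-1-i}[\mathcal T,\mathcal L]\mathcal T^iU\in\mathcal R_m .$$

Put $\mathcal E=\mathcal E_1+\sum_{j\le m+1}|\mathcal T^jU|_*^2$. Steps 1 and 2 and Lemma 7 give
$$\mathcal E'\le C_1\mathcal E+C_1(1+A)\mathcal E^{1/2},$$
and $\mathcal E(0)\le C_0$ by (2.3).

**Step 3: recovery of $M$.** Call a quantity *controlled* if its $L^2$ norm is at most $C_0\mathcal E^{1/2}+C_1\delta^{1/2}$. Elements of $\delta\mathcal R_m$ are controlled. So is $Z_0^jU$ for $j\le m+1$, because $\mathcal T^jU-Z_0^jU\in\varepsilon\mathcal R_m$.

Let $\alpha_3=0$ and $|\alpha|\le m$. Apply $Z^\alpha$ to (2.6) and (2.8). For fields tangent to the flat walls we have $\|\nabla X\|^2=\|\operatorname{div}X\|^2+\|\operatorname{curl}X\|^2$. Therefore
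$$\|\nabla Z^\alpha U\|\le C_0\big(\|Z_0Z^\alpha U\|+\|Z^\alpha U\|+\mathcal E^{1/2}\big)+C_1\delta^{1/2}.$$
By induction on the number of horizontal derivatives, all terms of $M$ with $\alpha_3=0$ are controlled.

Let $\alpha_3\ge1$. Then $Z^\alpha U\in\delta\mathcal R_m$ for $|\alpha|\le m+1$. For $|\alpha|\le m$ we also have $Z^\alpha G\in\delta\mathcal R_m$, so $Z^\alpha\partial_rU$ is controlled by (2.7).

Thus $M\le C_0\mathcal E^{1/2}+C_1\delta^{1/2}$, and Gronwall's inequality finishes the proof. ∎

## 4. The Lipschitz estimate

**Proposition 10.** *Under (2.2), $\|A\|_{L^4(0,T)}\le C_1$.*

This section contains the proof. By (2.7), it suffices to bound $h$ and $\Omega$.

### 4.1. Normalization

Use the vertical variable
$$y=\int_0^rN\in(0,L),\qquad N=\sqrt{n_0/\sigma}.$$
Multiply the four unknowns of (2.9) by the square roots of the respective weights $PN^{-1}(\sigma,1/n_0,\sigma,a_0)$. The corresponding energy norm then becomes the norm of $L^2(dx\,dy)$.

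Let $f$ be the normalized pair $(h,\Omega)$. Extend it to the circle $\mathbb S=\mathbb R/2L\mathbb Z$, with $h$ even and $\Omega$ odd. By (2.9),
$$\partial_tf=\delta^{-1}K+F,\qquad F=-v\cdot\nabla_hf+G_1f+G_0 ,\tag{4.1}$$
where $K$ is the normalized pair $(-\operatorname{div}_hv,\,n_0\nabla_h\zeta)$. We extend $K$ and $G_0$ with the parity of $f$. The matrix $G_1$ does not couple $h$ and $\Omega$, so both $v$ and $G_1$ are extended evenly.

Let $\Pi$ be the orthogonal projection in $L^2_x$ that removes the mean of $h$ and takes the gradient part of $\Omega$. Then $\Pi K=K$.

Write $\|\cdot\|_s$ for the norm of $L^2_yH^s_x$. Choose an even, real, smooth $\chi$, supported in $\frac12\le|\xi|\le2$, with $\sum_{\lambda\in2^{\mathbb Z}}\chi^2(\xi/\lambda)=1$ for $\xi\ne0$. Put $\Delta_\lambda=\chi(-i\partial_y/\lambda)$. Below, $\lambda\ge1$ is dyadic.

We use two elementary facts, for $2\le s\le m-2$. First, if $\varphi$ is a Schwartz function, $\varphi_\lambda=\varphi(-i\partial_y/\lambda)$, and $G$ is extended evenly, then
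$$\lambda^{1/2}\|[\varphi_\lambda,G]g\|_s+\|[\varphi_\lambda,G]g\|_{L^\infty_yH^s_x}\le C_1\|g\|_s .\tag{4.2}$$
Indeed, $G$ is bounded in $C^{1/2}_yH^s_x$ by Lemma 7, and $H^s_x$ is an algebra. So the commutator is dominated by convolution with $C_1\lambda|y|^{1/2}|\check\varphi(\lambda y)|$. This kernel has $L^1$ norm $O(\lambda^{-1/2})$ and $L^2$ norm $O(1)$.

Second, both the even and the odd extension of $g$ satisfy
$$\|\Delta_\lambda g\|_s\le C_0\lambda^{-1/2}\|g\|_{H^1(0,L;H^s_x)},\tag{4.3}$$
because integration by parts shows that their Fourier coefficients are $O(1/|\xi|)$.

### 4.2. The inverse of the fast operator

Fix $k\in\mathbb Z^2\setminus\{0\}$. Hats denote horizontal Fourier coefficients. For a horizontal vector field $X$, set $X^\parallel=-ik\cdot\hat X/|k|$. Before normalization, (2.9) gives
$$\partial_t\mathbf f_k=\delta^{-1}|k|\,\mathbf e_k+\mathbf F_k,\tag{4.4}$$
where
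$$\mathbf f_k=\big(\hat h,\ \Omega^\parallel,\ |k|\hat\zeta,\ \eta\sigma v^\parallel\big),\qquad
\mathbf e_k=\Big(v^\parallel,\ n_0\hat\zeta,\ \frac{(\sigma v^\parallel)_r-\Omega^\parallel}{|k|\sigma},\ -\hat q\Big).$$
The term $\mathbf F_k$ contains the transport terms and the remainders. These lie in $\mathcal R_1$, so Lemma 7 gives
$$\sum_k|k|^{2(m-2)}\big(\|\mathbf f_k\|^2+\|\mathbf F_k\|^2\big)\le C_1.\tag{4.5}$$

The key identity is $\mathbf f_k=S\mathbf e_k$, where
$$S\mathbf e=\Big(P^{-1}(Pe_2/n_0)_r-\eta a_0e_4,\ \ (\sigma e_1)_r-|k|\sigma e_3,\ \ |k|e_2/n_0,\ \ \eta\sigma e_1\Big).$$
Give $S$ the domain $H^1\times H^1_0\times L^2\times L^2$. It contains $\mathbf e_k$, because $\zeta$ vanishes on the walls. One integration by parts shows that $S$ is skew-symmetric for the weights $P(\sigma,1/n_0,\sigma,a_0)\,dr$.

From now on we use the normalized variables. In them,
$$S=S_0+S_1,\qquad S_0\mathbf e=(\partial_ye_2,\partial_ye_1,0,0),\qquad\|S_1\|_{L^2\to L^2}\le C_0|k| .$$
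The operator $S_0$ is skew-adjoint, hence so is $S$. Identify $(e_1,e_2)$ with the function $e_1+e_2$ on $\mathbb S$, where $e_1$ is even and $e_2$ is odd. Under this identification $S_0$ is $\partial_y$.

Duhamel's formula gives $\|e^{\tau S}-e^{\tau S_0}\|\le C_0|k||\tau|$. Write $\varphi_\lambda(S)=\varphi(-iS/\lambda)$. By Fourier inversion, for Schwartz $\varphi$,
$$\|\varphi_\lambda(S)-\varphi_\lambda(S_0)\|_{L^2\to L^2}\le C_0|k|/\lambda .\tag{4.6}$$
Finally, $\chi_\lambda(S_0)\mathbf e=(\Delta_\lambda e_1,\Delta_\lambda e_2,0,0)$. So $\chi_\lambda(S_0)\mathbf f_k$ and $\chi_\lambda(S_0)\mathbf F_k$ represent the $k$-th Fourier coefficients of $\Delta_\lambda\Pi f$ and $\Delta_\lambda\Pi F$.

### 4.3. An endpoint Besov bound

We claim that
$$\|\Delta_\lambda f\|_{m-3}+\|\Delta_\lambda F\|_{m-4}\le C_1\lambda^{-1/2}.\tag{4.7}$$

Since $\mathbf f_k=S\mathbf e_k$ and $S$ is skew-adjoint,
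$$\operatorname{Re}\langle\chi_\lambda(S)\mathbf f_k,\chi_\lambda(S)\mathbf e_k\rangle=0 .$$
So the singular term of (4.4) drops out:
$$\frac d{dt}\|\chi_\lambda(S)\mathbf f_k\|^2=2\operatorname{Re}\langle\chi_\lambda(S)\mathbf f_k,\chi_\lambda(S)\mathbf F_k\rangle .$$
Integrate in time, replace $S$ by $S_0$ using (4.6), and sum over $k$ with weight $(1+|k|^2)^{m-3}$. By (4.5), the total error is at most $C_1/\lambda$. Add the exact identity for $(1-\Pi)f$, which solves $\partial_t(1-\Pi)f=(1-\Pi)F$. This gives
$$\|\Delta_\lambda f(t)\|_{m-3}^2\le\|\Delta_\lambda f(0)\|_{m-3}^2+2\int_0^t\langle\Delta_\lambda f,\Delta_\lambda F\rangle_{m-3}+\frac{C_1}\lambda .$$

The first term on the right is at most $C_0/\lambda$, by (2.3) and (4.3). By (4.2) and (4.3),
$$\big\|\Delta_\lambda F+v\cdot\nabla_h\Delta_\lambda f-G_1\Delta_\lambda f\big\|_{m-3}\le C_1\lambda^{-1/2}.$$
The usual transport estimate in $H^{m-3}_x$, applied for each $y$, now bounds the integrand by $C_1(\|\Delta_\lambda f\|_{m-3}^2+\lambda^{-1})$. Gronwall's inequality gives (4.7) for $f$. The last display then gives it for $F$.

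### 4.4. Vertical dispersion

If $\phi\in L^2(\mathbb S)$ has frequencies in $\lambda/2\le|\xi|\le2\lambda$, then
$$\|e^{\tau\partial_y^{-1}}\phi\|_{L^4_\tau(0,\lambda^2;L^\infty)}\le C_0\lambda^{3/4}\|\phi\| .\tag{4.8}$$

To prove this, recall van der Corput's estimate [10, Theorem 2.2]: if $|\Phi''|\simeq\nu$ on an interval of length $l$, then the sum of $e^{i\Phi(j)}$ over its integers is $O(l\nu^{1/2}+\nu^{-1/2})$. Apply it with $\nu\simeq|\tau|\lambda^{-3}$ to the positive and negative frequencies separately. For $0<|\tau|\le\lambda^2$ we get
$$\Big|\sum_{\lambda/2\le|\xi|\le2\lambda}e^{i(\xi y-\tau/\xi)}\Big|\le C_0\Big(\frac{|\tau|^{1/2}}{\lambda^{1/2}}+\frac{\lambda^{3/2}}{|\tau|^{1/2}}\Big)\le C_0\frac{\lambda^{3/2}}{|\tau|^{1/2}} .$$
Convolution with $|\tau|^{-1/2}$ maps $L^{4/3}(\mathbb R)$ to $L^4(\mathbb R)$. The $TT^*$ argument gives (4.8).

Rescale time and add up $O(|k|)$ intervals. For any interval $I$ of length at most $t_\lambda:=\min(1,\delta\lambda^2)$, we obtain
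$$\|e^{t|k|\delta^{-1}\partial_y^{-1}}\phi\|_{L^4(I;L^\infty)}\le C_0(\delta\lambda^3)^{1/4}\|\phi\| .\tag{4.9}$$

We apply this to $g_{k,\lambda}=\chi_\lambda(S_0)\chi_\lambda(S)\mathbf f_k$. By (4.5)–(4.7),
$$\|\chi_\lambda(S)\mathbf f_k\|\le C_1|k|^{3-m}\lambda^{-1/2},\qquad\|\chi_\lambda(S)\mathbf F_k\|\le C_1|k|^{4-m}\lambda^{-1/2}.$$
Choose $\varphi\in C_c^\infty$ equal to $1/(i\xi)$ on the support of $\chi$. Then
$$\chi_\lambda(S)\mathbf e_k=\lambda^{-1}\varphi_\lambda(S)\chi_\lambda(S)\mathbf f_k .$$
Insert this in (4.4), and replace $\varphi_\lambda(S)$ by $\varphi_\lambda(S_0)$ using (4.6). The result is
$$\big\|(\partial_t-\delta^{-1}|k|\partial_y^{-1})g_{k,\lambda}\big\|\le C_1|k|^{5-m}\lambda^{-1/2}\Big(1+\frac1{\delta\lambda^2}\Big)\le C_1\frac{|k|^{5-m}\lambda^{-1/2}}{t_\lambda}.$$

Cover $[0,T]$ by at most $2/t_\lambda$ intervals of length at most $t_\lambda$. On each, use (4.9) and Duhamel's formula. Summing the fourth powers gives
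$$\|g_{k,\lambda}\|_{L^4_tL^\infty_y}\le C_1|k|^{5-m}\lambda^{-1/2}\Big(\frac{\delta\lambda^3}{t_\lambda}\Big)^{1/4}\le C_1|k|^{5-m}\big((\delta\lambda)^{1/4}+\lambda^{-1/4}\big).$$
By (4.5), (4.6) and Bernstein's inequality,
$$\|\chi_\lambda(S_0)^2\mathbf f_k-g_{k,\lambda}\|_{L^\infty_y}\le C_1|k|^{3-m}\lambda^{-1/2}.$$
Since $m\ge10$, we have $\sum_{k\ne0}|k|^{7-m}<\infty$. Therefore
$$\|\Delta_\lambda^2\Pi f\|_{L^4_tL^\infty_yH^2_x}\le C_1\big((\delta\lambda)^{1/4}+\lambda^{-1/4}\big).$$

The sum of the right side over dyadic $1\le\lambda\le1/\delta$ is bounded independently of $\delta$. Set
$$Q=1-\sum_{\lambda>1/\delta}\Delta_\lambda^2 .$$
This is a smooth low-frequency cutoff at scale $1/\delta$, and it is uniformly bounded on $L^\infty_y$. Treating the frequencies $|\xi|\le1$ by Bernstein's inequality, we conclude that
$$\|\Pi Qf\|_{L^4_tL^\infty_yH^2_x}\le C_1.\tag{4.10}$$

### 4.5. The remaining part

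Let $g=f-\Pi Qf$, and let $|\cdot|_\infty$ be the norm of $L^\infty_yH^2_x$. From (4.1),
$$\begin{aligned}
\partial_tg+v\cdot\nabla_hg={}&\delta^{-1}(1-Q)K+(1-\Pi Q)(G_1f+G_0)\\
&+\Pi[Q,v]\cdot\nabla_hf+[\Pi,v\cdot\nabla_h]Qf .
\end{aligned}$$
We estimate the four terms on the right.

*First term.* The extension of $K$ is continuous in $y$, because its odd component vanishes on the walls. By (2.7), $\partial_yK$ is a sum of terms $G\nabla_hf$ with $G$ even, and of extensions of terms $\nabla_hG$. So (4.2), (4.3) and (4.7) give $\|\Delta_\lambda\partial_yK\|_2\le C_1\lambda^{-1/2}$. Bernstein's inequality gives $|\Delta_\lambda^2K|_\infty\le C_1/\lambda$. Hence $|(1-Q)K|_\infty\le C_1\delta$.

*Second term.* It is bounded by $C_1(1+|f|_\infty)$.

*Third term.* It is bounded by $C_1$, by (4.2).

*Fourth term.* The symbol of $\Pi$ satisfies $|\Pi(k)-\Pi(k')|\,|k'|\le C|k-k'|$ on $\mathbb Z^2$. By Young's inequality for Fourier series, $[\Pi,v\cdot\nabla_h]$ has norm at most $C\|v\|_{H^5_x}$ on $H^2_x$. So this term is bounded by $C_1|f|_\infty$.

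Also $|g(0)|_\infty\le C_0$. The $H^2_x$ transport estimate, for each $y$, now yields
$$|g(t)|_\infty\le C_1+C_1\int_0^t\big(|g|_\infty+|\Pi Qf|_\infty\big).$$
By (4.10) and Gronwall's inequality, $|g|_\infty\le C_1$. Thus $f$ is bounded in $L^4_tL^\infty$, which proves Proposition 10. ∎

## 5. Uniform existence and its consequences

### 5.1. The compressible system

Propositions 9 and 10 give
$$M(t)\le C_0e^{C_1t}(1+C_1t^{3/4})+C_1\delta^{1/2}.$$
We may suppose $M(0)\le C_0$. Take $M_1=4C_0$, and then choose $T$ and $\delta_0$ so that the right side is at most $3C_0$. By (2.4), $|J-1|+|\varepsilon q|\le C_1\delta^{1/2}$. So for small $\delta_0$ all the inequalities in (2.2) improve. By continuity, they hold on $[0,T]$ as long as the solution exists.

By (2.1), the physical derivatives $(\partial_1^z,\partial_2^z,\delta\partial_z)^\alpha\nabla^zU$ lie in $\mathcal R_{|\alpha|}$. The same holds for $b$, which is a smooth function of $(r,\zeta)$. Lemma 7 and Proposition 10 give $\mathcal N_T\le C$.

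Taking $|\alpha|\le m$ and using (2.4), we also bound the physical $H^{m+1}$ norm by a constant that depends on $\delta$ but not on $\varepsilon$. The solution therefore continues to time $T$. This proves Theorem 6 for (S). We now return to physical coordinates.

### 5.2. The soundproof system

Fix $\delta$, the profiles and a smooth admissible datum $(u_0,\zeta_0)$. We let $\varepsilon\to0$ in (S).

We first correct $(0,u_0,\zeta_0)$ so that it is compatible. The compatibility conditions are equivalent to $(\varepsilon D_t)^jw|_{t=0}=0$ on the walls for $j\le m$. By (S), $(\varepsilon D_t)^jw$ is a differential expression of order $j$ in $U$, depending smoothly on $\varepsilon\ge0$. Its only term with $j$ normal derivatives is a nonvanishing multiple of $\partial_z^jq$ for odd $j$, and of $\partial_z^jw$ for even $j$.

For $j\ge1$ and $\varepsilon=0$, this expression vanishes at $(0,u_0,\zeta_0)$, since $\operatorname{div}(Pu_0)=0$. We can therefore enforce the conditions successively for $j=1,\dots,m$. At step $j$, add to $q_0$ or $w_0$ a term $g_j(x)z^j$ cut off near the bottom, and a similar term at the top. These corrections are $O(\varepsilon)$ in $C^\infty$.

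The resulting solutions exist on $[0,T]$ and are bounded in $H^{m+1}$. At $t=0$, $\partial_tU$ is bounded in $L^2$. Differentiate (S) in time. The terms with a factor $1/\varepsilon$ cancel in $L^2(P\,dx\,dz)$. The functions $\partial_ta$ and $\partial_t\sigma$ are bounded, because $\varepsilon\partial_tq$ and $\partial_tr$ are. Hence $\partial_tU$ is bounded in $L^\infty_tL^2$, uniformly in $\varepsilon$.

A subsequence therefore converges in $C_tH^m$. The limit satisfies $\operatorname{div}(Pu)=0$, and $\varepsilon^{-1}\nabla q$ converges weakly to a gradient. So the limit solves (S$_0$), lies in $L^\infty_tH^{m+1}$ and inherits the bound on $\mathcal N_T$. Uniqueness follows from the usual $L^2$ estimate for the difference of two classical solutions. This completes the proofs of Theorems 6 and 1. ∎

### 5.3. The corollaries

*Proof of Corollary 4.* Write $\rho=\bar\rho(z-\delta\zeta)$, divide the velocity by $\delta$, and use the time $\delta t$. This gives (S$_0$) with
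$$P=1,\qquad\sigma=\bar\rho,\qquad n=\frac{\bar\rho(r)-\bar\rho(z)}{z-r}>0 .$$
Apply Theorem 6 with $m=10$. ∎

*Proof of Corollary 5.* The velocity is uniformly $C^{1/2}$ in $r$, and $z-r=O(\delta)$. So it suffices to argue in isentropic coordinates.

On each surface $r=\text{const}$, the right side of (2.10) is exact. Hence $V=\mathbb P_h(v+\delta w\nabla_h\zeta)$ satisfies
$$\partial_tV+\mathbb P_h(v^\perp\operatorname{curl}_hV)=0 .$$
The field $V$ is bounded in $H^1_rH^{m-2}_x$, and $\partial_tV$ is bounded in $L^2$. So a subsequence converges in $C_tC_rH^3_x$ to some $\bar v$.

The equations for $h$ and $\zeta$ show that $\operatorname{div}_hv$ and $w$ tend to zero as distributions. Thus $u\rightharpoonup(\bar v,0)$, and we can pass to the limit in the equation for $V$. The limit solves the two-dimensional Euler equations for each $r$. Uniqueness in $H^3$ gives convergence of the whole family. ∎

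### 5.4. The walls must be isentropic

Suppose $b_0$ is fixed and is not constant on one wall. Suppose also that solutions of (E), with data bounded in $H^{m+1}$, are bounded in $L^4(0,T;W^{1,\infty})$ as $\varepsilon\to0$.

On that wall $b$ is transported. So along some wall trajectory, $\nabla_hb$ stays close to a fixed nonzero vector for a time independent of $\varepsilon$. Since $\theta$ is transported, it stays bounded in $W^{1,\infty}$. The vorticity $\omega=\operatorname{curl}(u/\theta)$ satisfies
$$D_t\omega=\delta^{-1}\theta^{-2}\,\nabla b\times e_z+O\big(\|u\|^2_{W^{1,\infty}}\big).$$
Along the trajectory this gives $|\omega|\ge ct/\delta-C$ for small $t$, which contradicts the assumed bound.

## 6. Proof of Theorem 2

Note that $\varrho=\eta+\kappa/\delta=(\varepsilon+\kappa)/\delta$. In this section, $O(\cdot)$ refers to the $L^2$ norm, uniformly in time, unless stated otherwise.

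By Theorem 1, both solutions are bounded in $H^1\cap L^\infty$. Their $H^2$ and $W^{1,\infty}$ norms are at most $C/\delta$. The function
$$\mathsf A(t)=1+\|\nabla(u,u^*,b^*)(t)\|_{L^\infty}$$
is bounded in $L^4(0,T)$. We show that both solutions approximately solve the same system, after adding correctors in the manner of [19].

**Step 1: splitting.** We have $\theta=1+O(\kappa)$ in $W^{1,\infty}$. So $\check u=u/\theta$ equals $u+O(\kappa)$ in $H^1$, and
$$D_t\check u+\varepsilon^{-1}\nabla q=\frac{b}{\delta\theta\bar\theta}e_z.\tag{6.1}$$
Write $\check u=s+\nabla\phi$, with $s=\mathbb P\check u$ and $\int P_\circ a_\circ\phi=0$. Let $\omega=\operatorname{curl}\check u$. Modulo gradients,
$$\check u\cdot\nabla\check u=s\cdot\nabla s+\omega\times\nabla\phi .$$
Consequently
$$\begin{aligned}
\partial_ts+\mathbb P(s\cdot\nabla s-\delta^{-1}be_z)&=-\mathbb P(\omega\times\nabla\phi)+O(\varrho),\\
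\partial_tb+s\cdot\nabla b+\delta^{-1}\Theta's_3&=-\nabla\phi\cdot(\nabla b+\delta^{-1}\Theta'e_z)+O(\varrho).
\end{aligned}\tag{6.2}$$
Theorem 1, the curl of (6.1) and the gradient of the equation for $b$ give
$$\|\nabla_{t,x,z}(\omega,\nabla b)\|+\|(\omega,\nabla b)\|_{L^\infty}\le C/\delta.\tag{6.3}$$
By Neumann regularity, $\mathbb P$ is bounded on $H^1$ and on $W^{1,4}$. In particular $\|s\|_{L^\infty}\le C\mathsf A$.

**Step 2: the acoustic terms are time derivatives.** Consider the Neumann operator
$$\mathcal H=-(P_\circ a_\circ)^{-1}\operatorname{div}(P_\circ\nabla\,\cdot\,)$$
on $L^2(P_\circ a_\circ)$. Let $\mathcal K$ be its inverse on the orthogonal complement of the constants, extended by zero on constants.

The pressure equation and the gradient part of (6.1) give
$$\varepsilon\partial_tq=\mathcal H\phi+O(\varepsilon+\kappa),\qquad\varepsilon\partial_t\nabla\phi+\nabla q=O(\eta).$$
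Put $\psi=\mathcal Kq$ and $\psi_1=\mathcal K\phi$. Both are bounded in $H^3\subset W^{1,\infty}$. With errors in $H^2$, they satisfy
$$\varepsilon\partial_t\psi=\phi+O(\varepsilon+\kappa),\qquad\varepsilon\partial_t\psi_1=-\psi+O(\eta).\tag{6.4}$$

**Step 3: correctors.** Define $X=(s,b)$ and $\tilde X=(\tilde s,\tilde b)$, where
$$\tilde s=s+\mathbb P\big(\varepsilon\,\omega\times\nabla\psi-\kappa\Theta'\partial_z\psi_1\,e_z\big),\qquad\tilde b=b+\varepsilon\nabla\psi\cdot\nabla b+\eta\Theta'\partial_z\psi .$$
By (6.3), $\tilde X-X=O(\varrho)$ in $H^1$. Also $\tilde s-s=O(\varepsilon+\kappa)$ in $L^2$.

By (6.3) and (6.4), the time derivatives of the terms containing $\psi$ cancel the right sides of (6.2), up to $O(\varrho)$. Replacing $X$ by $\tilde X$ in the singular terms costs $O(\varrho)$, apart from the term
$$-\frac\eta\delta\,\mathbb P(\Theta'\partial_z\psi\,e_z).$$
Since $\kappa/\varepsilon=\eta/\delta$, the time derivative of the $\psi_1$ term cancels it up to $O(\eta^2/\delta)=O(\varrho)$. Thus
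$$\partial_t\tilde X+\delta^{-1}\mathcal A\tilde X+\mathbf P(s\cdot\nabla X)=O(\varrho),\tag{6.5}$$
where $\mathcal A(s,b)=(-\mathbb P(be_z),\Theta's_3)$ and $\mathbf P=\operatorname{diag}(\mathbb P,1)$.

For the soundproof solution, put $X^*=(u^*,b^*)$. Let $\tilde X^*=(\mathbb P(u^*/\theta^*),b^*)$ for (PI), and $\tilde X^*=(\mathbb Pu^*,b^*)$ for (AN). Since $\operatorname{div}(P_\circ u^*)=O(\kappa)$, we have $\tilde X^*-X^*=O(\kappa)$ in $H^1$. Projecting the momentum equation, after dividing it by $\theta^*$ in the case of (PI), gives
$$\partial_t\tilde X^*+\delta^{-1}\mathcal A\tilde X^*+\mathbf P(u^*\cdot\nabla X^*)=O(\varrho).\tag{6.6}$$

**Step 4: stability.** On the range of $\mathbf P$, the operator $\mathcal A$ is skew-symmetric for the norm
$$\|(s,b)\|_\circ^2=\int P_\circ\big(|s|^2+b^2/\Theta'\big).$$
Let $\Xi=\tilde X-\tilde X^*$. Then $X-X^*=\Xi+O(\varrho)$ in $H^1$, so
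$$s\cdot\nabla X-u^*\cdot\nabla X^*=s\cdot\nabla\Xi+(s-u^*)\cdot\nabla X^*+O(\mathsf A\varrho).$$
Subtract (6.6) from (6.5) and test with $\Xi$. Integrate the transport term by parts, using $\operatorname{div}(P_\circ s)=0$ and $s_3=0$ on the walls. This gives
$$\frac d{dt}\|\Xi\|_\circ^2\le C\mathsf A\,\big(\|\Xi\|_\circ^2+\varrho^2\big).$$
Gronwall's inequality proves $d(t)\le C(d(0)+\varrho)$.

**Step 5: acoustic energy.** Use the variables of (S). Let $\mathsf P(\varpi)=\varpi^{1/(\gamma-1)}$, so that $\partial_t\mathsf P+\operatorname{div}(\mathsf Pu)=0$. Define
$$\Phi=\delta^{-2}\int_r^z(z'-r)\,n(r,z')\,dz',\qquad\mathcal I=\int_0^q\tau\,\mathsf P'(\bar\varpi+\varepsilon\tau)\,d\tau .$$
Then $D_t\Phi=\delta^{-1}n\zeta w$ and $\partial_t\mathcal I=\varepsilon^{-1}q\,\partial_t\mathsf P$. Hence (E) conserves
$$E=\int\Big(\mathsf P\big(\tfrac12\sigma|u|^2+\Phi\big)+\mathcal I\Big).$$
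Likewise, each soundproof model conserves $E^*=\int P(\frac12\sigma|u^*|^2+\Phi)$, computed with its own profiles and its own $\zeta$.

The profiles of the three systems differ by $O(\kappa)$, and $\Phi$ is a uniformly Lipschitz function of $b$. Also $\mathcal I=\frac12P_\circ a_\circ q^2+O(\varepsilon+\kappa)$. By the orthogonality of $\mathbb P$,
$$|E-E^*-E_{\rm ac}(t)|\le C\big(d(t)+\varepsilon+\kappa\big).$$
Since $E-E^*$ is constant, Step 4 completes the proof. ∎

## 7. Proof of Theorem 3

**Step 1: normal modes.** The linear parts of (E), (PI) and (AN) are skew-symmetric for the inner product $\langle\cdot,\cdot\rangle$ with weights
$$P\big(\bar a,\ 1/\bar\theta,\ 1/(\bar\theta^2\Theta')\big)\quad\text{on }(q,u,b).$$
Look for modes proportional to $e^{ikx_1-i\omega t/\delta}$, with $k\in\mathbb N$ and $\omega>0$. Put $W=Pw$ for (E) and (PI), and $W=Pw/\bar\theta$ for (AN). Eliminating the other unknowns gives
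$$-\Big(\frac{gW'}{k^2-\varsigma\bar a/\bar\theta}\Big)'+gW=\Lambda\frac{\Theta'}{\bar\theta}gW,\qquad W(0)=W(1)=0,\qquad\Lambda=\omega^{-2},\tag{7.1}$$
with the following coefficients.

| System | $g$ | $\varsigma$ |
|---|---|---|
| (E) | $1/(\bar\theta P)$ | $\kappa\omega^2$ |
| (PI) | $1/(\bar\theta P)$ | $0$ |
| (AN) | $\bar\theta/P$ | $0$ |

To recover the other components, set $\hat p=i\omega gW'/(k^2-\varsigma\bar a/\bar\theta)$. Then $b=-i\Theta'w/\omega$, $v_2=0$ and $v_1=k\bar\theta\hat p/\omega$, with the factor $\bar\theta$ omitted for (AN). For (E), $q=\eta\hat p$.

At $\kappa=0$ the three problems coincide and have simple eigenvalues. By the implicit function theorem, each eigenpair continues smoothly in $\kappa$ in each problem.

**Step 2: some frequency is wrong at order $\kappa$.** Let a dot denote $\partial_\kappa$ at $\kappa=0$, and put $Y=\sqrt g\,W$. When $\varsigma=0$, equation (7.1) reads
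$$k^{-2}(-Y''+VY)+Y=\Lambda(\Theta'/\bar\theta)Y,\qquad V=(\sqrt g)''/\sqrt g .$$
Set $V_1=\dot V_{\rm AN}-\dot V_{\rm PI}$. This smooth function does not depend on the mode. Differentiating the eigenvalue problems and testing with the eigenfunction gives
$$k^2(\dot\Lambda_{\rm E}-\dot\Lambda_{\rm PI})\int\Theta'Y^2=\frac{\omega^2}{k^2}\int a_\circ gW'^2,\qquad k^2(\dot\Lambda_{\rm AN}-\dot\Lambda_{\rm PI})\int\Theta'Y^2=\int V_1Y^2 .\tag{7.2}$$
Thus $\dot\Lambda_{\rm E}\ne\dot\Lambda_{\rm PI}$ for every mode.

For (AN), fix $0<\nu<\min\Theta'$. At $\kappa=0$ and for $\omega^2$ near $\nu$, the Liouville–Green approximation gives the solution vanishing at $z=0$ as
$$Y=\sqrt2\,(\Theta'-\omega^2)^{-1/4}\sin\Big(\frac k\omega\int_0^z\sqrt{\Theta'-\omega^2}\Big)+O(k^{-1}),$$
where the derivative of the error is $O(1)$. By the intermediate value theorem applied to $Y(1)$, there are modes with $k\to\infty$ and $\omega^2\to\nu$. Along them, the difference of the right sides in (7.2) tends to
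$$\int_0^1\Big(a_\circ(\Theta'-\nu)^{1/2}-V_1(\Theta'-\nu)^{-1/2}\Big)dz .$$
This function of $\nu$ is analytic on $(-\infty,\min\Theta')$ and tends to $+\infty$ as $\nu\to-\infty$. So it is nonzero for some $\nu\in(0,\min\Theta')$. Hence $\dot\Lambda_{\rm E}\ne\dot\Lambda_{\rm AN}$ for some mode.

For either model we can therefore fix a mode whose compressible and soundproof frequencies satisfy
$$\omega-\omega^*=c_1\kappa+O(\kappa^2),\qquad c_1\ne0 .$$
The corresponding eigenvectors satisfy $\Psi=(0,\Psi^*)+O(\eta)$ in $L^\infty$.

**Step 3: nonlinear dephasing.** Choose $\chi\in C_c^\infty(0,1)$ with $\int\chi W\ne0$ at $\kappa=0$. Take $b_0=\beta\chi(z)\cos kx_1$, with $0<\beta\le1$. The data vanish near the walls, so they are admissible.

The substitution $U=\beta U'$, $t=t'/\beta$ turns (S) and (S$_0$) into the same systems with parameters $(\beta\varepsilon,\beta\delta)$. Theorem 6 therefore bounds both solutions by $C\beta$ in $H^1\cap L^\infty$ on $[0,T]$, with $C$ independent of $\beta$. For (PI), testing the momentum equation with $P\nabla p$ gives $\delta\|\nabla p\|\le C\beta$.

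The nonlinear terms of the three systems are
$$u\cdot\nabla(q,u,b),\qquad(\gamma-1)q\operatorname{div}u,\qquad\eta b\nabla q,\qquad\kappa\delta b\nabla p .$$
All are $O(\beta^2)$ in $L^1$. So the amplitudes $I=\langle(q,u,b),\Psi\rangle$ and $I^*=\langle(u^*,b^*),\Psi^*\rangle$ satisfy
$$|I(t)-e^{-i\omega t/\delta}I(0)|+|I^*(t)-e^{-i\omega^*t/\delta}I^*(0)|\le C\beta^2t .$$
Moreover $|I(0)|\ge c\beta$ and $I(0)-I^*(0)\to0$.

Let $t_0=\min(T,1/|c_1|)$ and $t_\varepsilon=t_0\delta/\kappa$. Since $\mu\le2/3$, we have $\delta\le\kappa$, so $t_\varepsilon\le t_0$. The phase difference $(\omega-\omega^*)t_\varepsilon/\delta$ tends to $c_1t_0$. Therefore
$$\liminf_{\varepsilon\to0}|I(t_\varepsilon)-I^*(t_\varepsilon)|\ge c\beta\,|1-e^{ic_1t_0}|-C\beta^2t_0,$$
which is positive for a small fixed $\beta$.

Finally, the gradient $u-\mathbb Pu$ is orthogonal to the velocity of $\Psi^*$ up to $O(\kappa)$. Hence $|I(t)-I^*(t)|\le C(d(t)+\eta)$. Since $\eta\to0$, this proves $\liminf_{\varepsilon\to0}d(t_\varepsilon)>0$. ∎
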